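# Almost representations of C\*-algebras on Hilbert spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $A$ be a C\*-algebra and $H$ a Hilbert space. Pop [16] showed that one inequality at the first matrix level decides whether a normed bimodule can be represented on a Hilbert space. In his work, as in Smith's [19], an exact module action takes the place of matrix norms. We ask what survives when the action is only approximate.

For a bounded linear map $\varphi:A\to B(H)$, put
$$\operatorname{def}(\varphi)=\sup_{\|a\|,\|b\|\le1}\|\varphi(ab)-\varphi(a)\varphi(b)\|,$$
and call $\varphi$ *selfadjoint* if $\varphi(a^*)=\varphi(a)^*$. Is a selfadjoint map of small defect close to a representation?

Johnson [10] proved this for amenable $A$. Some other domains, such as $B(\ell^2)$, can be treated through their amenable subalgebras [3]. Nonlinear maps on finite-dimensional and AF algebras are studied in [12]. For groups, the analogous statement is true in the amenable case [11] and false for every group containing $\mathbb F_2$ [2]. The recent solution of Kadison's similarity problem [13] settles the question for completely positive $\varphi$. A map of small defect, however, need not be completely bounded.

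We prove that no hypothesis on $A$ is needed.

**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $A$ be a C\*-algebra, let $N$ be $B(H)$ or any injective von Neumann algebra, and let $\varphi:A\to N$ be bounded, linear and selfadjoint. Then there is a $*$-homomorphism $\sigma:A\to N$ with*
$$\|\varphi-\sigma\|\le C\operatorname{def}(\varphi).$$

To our knowledge, even the qualitative statement is new for $C^*(\mathbb F_2)$, $C^*_r(\mathbb F_2)$ and the free group factors.

Section 2 studies multilinear forms that are harmonic for a random walk on the unitary group of a type II₁ algebra. Its fundamental lemma computes such forms on words in free unitaries. Section 3 factors a unitary matrix as a column, a single element and a row, in a way suited to that lemma. Section 4 deduces the following statement on automatic complete boundedness.

**Theorem 2.** *Let $u_1,u_2,u_3,\varphi:A\to B(H)$ be bounded linear maps such that*
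$$\|u_1(a)u_2(b)u_3(c)-\varphi(abc)\|\le\delta\|a\|\|b\|\|c\|\qquad(a,b,c\in A).$$
*Then there is a linear map $w:A\to B(H)$ with $\|w-\varphi\|\le\delta$ and $\|w\|_{cb}\le\|u_1\|\|u_2\|\|u_3\|$.*

The case $\delta=0$ contains the similarity theorem of [13]. What matters here is that the error is measured in the ordinary norm, while the conclusion controls all matrix levels. Section 5 derives Theorem 1.

Several ideas come from elsewhere. We associate three with [13, 14] and claim no priority for them: averaging along a random walk, first-letter behaviour in a free product, and comparing the two ends of a shift. Harmonic operators for II₁ factors are studied in [6]. The measure in Lemma 2.1 is built with record steps, as in [7]. The norm estimates of Section 3 follow the method of [18], and averaging over isometries is used in [5].

## 2. Definitions and basic results

In Sections 2 and 3, $M$ is a type II₁ von Neumann algebra with separable predual and a faithful normal tracial state. Fix $d\ge1$ and write $M=M_d\otimes P$. Let $Z$ be the centre of $P$. The generators $g_1,\dots,g_r$ of $\mathbb F_r$ are called *letters*. Put
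$$\mathcal A=M_d\otimes\big(P*C^*(\mathbb F_r)\big),\qquad \mathcal P=P*_Z\big(Z\bar\otimes\,\mathrm{vN}(\mathbb F_r)\big).$$
The first free product is the full unital one, and the second is the tracial amalgamated one.

Let $q:\mathcal A\to M_d\otimes\mathcal P$ be the canonical map, and set $\|W\|_{\rm red}=\|qW\|$. Let $T:\mathcal P\to Z$ and $E:M_d\otimes\mathcal P\to M$ be the trace-preserving expectations. We write $E(W)$ for $E(qW)$.

Substituting unitaries of $P$ for the letters gives a $*$-homomorphism $\mathcal A\to M$. The torus $\mathbb T^r$ acts on $\mathcal A$ by $\alpha_\lambda(g_i)=\lambda_ig_i$. The map $E$ is invariant under $\alpha_\lambda$, and under the substitutions $g_i\mapsto bg_ib'$ with $b,b'\in U(P)$.

For a countably supported probability measure $\mu$ on $U(P)$, let $w_t$ be the product of $t$ independent steps of law $\mu$. Fix a Banach limit and define a mean on $U(P)$ by
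$$m(f)=\operatorname{LIM}_t\ \mathbf E f(w_t).$$
Then $\mu*m=m*\mu=m$. Means of operator-valued functions are taken weak\*. We write $\mathbb E=m_{g_1}\cdots m_{g_r}$ for the iterated mean, with $g_r$ averaged first.

**Lemma 2.1.** *One can choose $\mu$, with $\|\cdot\|_2$-dense support, so that $\mathbb EW=E(W)$ for every $r$ and every $W\in\mathcal A$.*

**Proof.** For a monomial $W$ in one letter and its inverse, with coefficients in $P$, put
$$e_W(u)=\|T(W(u))-T(qW)\|_2 .$$
Popa's theorem [17] says that, if $P$ is a factor, there is a sequence of unitaries along which every $e_W$ tends to zero. A measurable choice in the central decomposition gives the same statement for our $P$.

Enumerate the monomials $W_j$ with coefficients in a countable $\|\cdot\|_2$-dense subset of the unit ball, and put $e=\sum2^{-j}e_{W_j}$. Let $(v_k)$ be dense in $U(P)$. Recursively choose unitaries $u_k$ such that $e(bu_kb')\le1/k$ whenever $b,b'$ are products of at most $k^2$ elements of $\{u_j,v_j:j<k\}$. Take $\mu$ proportional to
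$$\sum_k\big(k^{-2}\delta_{u_k}+2^{-k}\delta_{v_k}\big).$$

Among $t$ steps, each of the following events has probability tending to zero:

- no $u$-step has index at least $t^{3/4}$;
- two $u$-steps have the same such index;
- some $v$-step has such an index.

Outside these events, $w_t=bu_kb'$ as above, with $k\ge t^{3/4}$. Thus $e_W(w_t)\to0$ in probability, for every $W$.

Induction on $r$ now gives $\mathbb E\|T(W)-T(qW)\|_2=0$ for monomials in $r$ letters. Indeed, freeze $g_1,\dots,g_{r-1}$. The limit in $g_r$ is a universal polynomial in the traces of monomials in the frozen letters, and the same polynomial computes $T(qW)$ in $\mathcal P$. The lemma follows by linearity and density. ∎

We fix this $\mu$. Let $\nu$ be the mean on $U(M)$ given by $v\otimes g$, where $v$ is Haar distributed in $U(d)$ and $g$ has law $m$.

**Definition 2.2.** Let $B$ be a bounded, separately normal bilinear form on $M$ with $B(xv,y)=B(x,vy)$ for $v\in M_d$.

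- It is *left harmonic* if $B(x,y)=\sum_u\mu(u)B(xu,u^*y)$.
- It is *right harmonic* if $B(x,y)=\sum_u\mu(u)B(xu^*,uy)$.

A bounded trilinear form is *harmonic* if it is left harmonic in its first two variables and right harmonic in its last two. For operator-valued maps, these conditions refer to matrix coefficients.

**Lemma 2.3.** *If $B$ is bounded and separately normal, then $\nu_gB(xg,g^*y)$ is left harmonic and $\nu_hB(xh^*,hy)$ is right harmonic. Every left or right harmonic form $B'$ satisfies*
$$|B'(x,y)|^2\le\rho(xx^*)\,\rho(y^*y)\tag{2.1}$$
*for some normal positive functional $\rho$.*

**Proof.** The noncommutative Grothendieck inequality [8] gives a normal positive $\psi$ with
$$|B(x,y)|^2\le\psi(x^*x+xx^*)\,\psi(y^*y+yy^*).$$
By Lemma 2.1, both $\nu_g(gzg^*)$ and $\nu_g(g^*zg)$ equal the centre-valued trace $\operatorname{ctr}(z)$. By Cauchy–Schwarz, the two averages of $B$ satisfy (2.1) with $\rho=\psi+\psi\circ\operatorname{ctr}$. In particular they are separately normal. The remaining conditions follow from the invariance of $m$ and of Haar measure. Finally, a harmonic form equals its own average. ∎

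A *left word* is a product $g_{i_1}x_1\cdots g_{i_k}x_k$, and a *right word* is a product $x_kg_{i_k}\cdots x_1g_{i_1}$. In both cases $x_j\in M$ and the letters are distinct. The empty product is allowed.

**Lemma 2.4 (fundamental).** *Let $F$ be harmonic. Let $a$ be a left word and $c$ a right word, with no letter in common. Then, for every $W\in\mathcal A$,*
$$\mathbb E\,F(a,W,c)=F\big(1,E(aWc),1\big).$$

**Proof.** We first treat one letter. Let $B$ be left harmonic, let $x_1,x_2\in M$, and let $V:U(P)\to M$ be bounded. Put $\Phi(g)=gx_2V(g)$. Suppose that $m_g\Phi(bg)=m\Phi$ for every $b\in U(P)$. We claim that
$$m_gB\big(x_1gx_2,V(g)\big)=B(x_1,m\Phi).\tag{2.2}$$

For a unitary $w$, define $f_w(y)=B(x_1w,w^*y)$. By (2.1), these functionals form a bounded family in the dual of the Hilbert space $L^2(M,\rho)$. Harmonicity makes $f_{w_t}$ a martingale, so it converges in mean square. In particular,
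$$\mathbf E\|f_{w_tu}-f_{w_t}\|^2\to0\qquad(u\in\operatorname{supp}\mu).$$

If $x_2=v\otimes u$ with $v\in M_d$ and $u\in\operatorname{supp}\mu$, then $B(x_1wx_2,V(w))=f_{wu}(\Phi(w))$. Hence
$$\mathbf E\,\big|B(x_1w_tx_2,V(w_t))-f_{w_t}(\Phi(w_t))\big|\to0 .$$
Both terms are linear in $x_2$. By (2.1), they are $\|\cdot\|_2$-continuous in $x_2$ on bounded sets, uniformly in $t$. So the convergence holds for every $x_2\in M$.

For large $s$ and $t\ge s$, replacing $f_{w_t}$ by $f_{w_s}$ causes a uniformly small error. For fixed $s$,
$$\operatorname{LIM}_t\mathbf Ef_{w_s}(\Phi(w_t))=\mathbf Ef_{w_s}\big(m_g\Phi(w_sg)\big)=\mathbf Ef_{w_s}(m\Phi)=B(x_1,m\Phi).$$
This proves (2.2). Reading the walk from right to left gives the mirror statement for right harmonic forms.

Now write $a=a_la^l$, where $a_l$ is the part of $a$ before its first letter of index greater than $l$. Write $c=c^lc_l$ symmetrically, and let $\mathbb E_{>l}=m_{g_{l+1}}\cdots m_{g_r}$. We show by downward induction that
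$$\mathbb E_{>l}F(a,W,c)=F\big(a_l,\ \mathbb E_{>l}(a^lWc^l),\ c_l\big).$$
This is trivial for $l=r$. To pass from $l$ to $l-1$, apply $m_{g_l}$.

If $g_l$ occurs in neither $a_l$ nor $c_l$, use normality in the middle variable.

If it occurs in $a_l$, then $a_l=a_{l-1}g_lx_2$, and $a_{l-1}$, $x_2$, $c_l$ involve only earlier letters. Apply (2.2) with
$$B=F(\cdot,\cdot,c_l),\qquad \Phi=\mathbb E_{>l}(a^{l-1}Wc^{l-1}).$$
The hypothesis on $\Phi$ follows from Lemma 2.1, with the earlier letters frozen, and from the invariance of $E$ under $g_l\mapsto bg_l$.

If $g_l$ occurs in $c_l$, use the mirror statement. The case $l=0$, together with Lemma 2.1, is the assertion. ∎

## 3. Factorization of unitary matrices

For a letter $g$, let $p_g^+$ and $p_g^-$ be the projections of $L^2(\mathcal P)$ onto the reduced words that begin with a positive, respectively negative, power of $g$. These projections commute with $Z$, and
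$$g=p_g^+g+gp_g^-,\qquad p_g^{\epsilon}\,x\,p_{g'}^{\epsilon'}=\delta_{gg'}\delta_{\epsilon\epsilon'}\,T(x)\,p_g^\epsilon .\tag{3.1}$$
Here $x$ is any element of the algebra generated by $P$ and the letters other than $g,g'$.

Fix a unitary $X\in M_n(M)=M_{nd}(P)$, and put $\kappa=(nd)^{-1/2}$. Call a scalar unitary of size $nd$ *flat* if all its entries have modulus $\kappa$. Let $\Omega$ be the Fourier matrix, which is flat. Let $\Delta_1,\Delta_2,\Delta_3$ be diagonal matrices of size $nd$ whose diagonal entries are $3nd$ distinct letters. Consider the unitary
$$S=\Delta_1\Omega\Delta_2\Omega\Delta_3X^*\in M_n(\mathcal A).$$

For a polynomial in the letters, let $Q$ delete the monomials in which a letter is repeated. We use the same notation for polynomials in the inverse letters.

**Lemma 3.1.** *For $k\ge1$, $\|S^k-QS^k\|_{\rm red}\le C_k\kappa$, where $C_k$ depends only on $k$.*

**Proof.** Split each $\Delta$ as $\Delta^++\Delta^-$, with diagonal entries $p_g^+g$ and $gp_g^-$. By (3.1), $\Delta_j^-V\Delta_{j'}^+=0$ for every $V\in M_{nd}(P)$.

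Let $V$ be flat. Every row of $V\Delta^+$ has norm at most $\kappa$, because the $p_g^+$ are mutually orthogonal.

If $V'\in M_{nd}(P)$ is unitary, the same bound holds for each row of $V'\Delta_j^+V\Delta_{j'}^+$. Indeed, for the $i$-th row $(z_l)_l$, (3.1) gives $z_l^*z_{l'}=0$ when $l\ne l'$, and
$$\|z_l\|^2\le\kappa^2\Big\|\sum_{i'}T(V'^*_{ii'}V'_{ii'})\Big\|=\kappa^2 .$$
Symmetrically, the columns of $\Delta^-V$ and of $\Delta_j^-V\Delta_{j'}^-V'$ have norm at most $\kappa$.

Let $B$ be a segment of the product $S^k$ lying strictly between two occurrences of the same $\Delta_j$. We allow diagonal scalar unitaries to be inserted next to its factors $\Delta$. Thus
$$B=V_0\Delta V_1\cdots\Delta V_s,\qquad 2\le s<3k.$$
At least one of any two consecutive $V_i$ is flat, and so is at least one of $V_0,V_s$.

On splitting every $\Delta$, only the $s+1$ terms with all $\Delta^+$ before all $\Delta^-$ survive. Suppose $V_0$ is flat. In each surviving term, either the first $\Delta$ is a $\Delta^+$, or the last two are $\Delta^-$. In both cases one of the preceding row or column bounds applies. The case of flat $V_s$ is symmetric. Hence every entry of $B$ has norm at most $3k\kappa$.

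Expand $S^k$ over the indices $i_1,\dots,i_{3k}$ of its diagonal factors. The operation $Q$ multiplies each term by $\prod(1-\delta_{i_pi_{p'}})$, over the pairs $p<p'$ congruent modulo $3$. So $1-Q$ is a signed sum of at most $2^{9k^2}$ nonempty products of Kronecker symbols.

In each product, retain one symbol. Write each of the others as $\delta_{ii'}=\mathbf E(\omega_i\bar\omega_{i'})$, using independent random phases. The resulting operator is an average of operators $U\operatorname{diag}(B_{ii})U'$, with $U,U'$ unitary and $B$ as above. Its norm is at most $3k\kappa$. ∎

**Proposition 3.2.** *Given $n$ and $\eta>0$, the following holds for all sufficiently large $d$. For every unitary $X\in M_n(M)$ there are a column $a\in M_{n,1}(\mathcal A)$, a row $c\in M_{1,n}(\mathcal A)$ and an element $Y\in\mathcal A$ such that:*

1. *the entries of $a$ are sums of left words, and those of $c$ are sums of right words;*
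2. *$Y$ is a sum of eigenvectors of $\alpha$ whose characters have all exponents in $\{0,-1\}$;*
3. *$\|Y\|_{\mathcal A}\le1+\eta$;*
4. *$E(aa^*)$, $E(c^*c)$ and $E(aYc)$ are within $\eta$ of $1$, $1$ and $X$, respectively.*

**Proof.** On the circle, take $\chi(z)=|(1+z)/2|^{2j}$, with $j$ so large that $2n^2\|\chi\|_2\le\eta/2$. Let $p$ be a high power of $\chi$, normalized so that
$$\int p^2=1,\qquad \beta:=\int p^2\chi\ge1-\eta/2 .$$
Choose $k$ larger than the degrees of $p$ and $\chi$, and put
$$f=z^kp,\qquad \gamma=z^{-2k}\chi .$$
Then $f$ involves only positive powers of $z$, and $\gamma$ only negative powers. These choices do not depend on $d$ or $X$.

Take a column $s=(s_i)$ and a row $t=(t_j)$, each made of $n$ new letters. Define
$$a_0=f(S)s,\qquad y_0=s^*\gamma(S)t^*,\qquad c_0=tf(S)X .$$
Every monomial of $a_0$ begins with a letter. Every monomial of $c_0$ ends with a letter, because $X$ cancels the final $X^*$.

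Torus invariance gives $E(S^l)=0$ for $l\ne0$. Averaging first over the phases of the new letters, we obtain
$$E(a_0a_0^*)=E(c_0^*c_0)=1,\qquad E(a_0y_0c_0)=\Big(\int f^2\gamma\Big)X=\beta X.\tag{3.2}$$

Write $\gamma(S)=(\gamma_{ij})_{i,j\le n}$. By (3.1),
$$y_0=\sum_{i,j}p_{s_i}^-s_i^*\gamma_{ij}t_j^*p_{t_j}^++\sum_{i,j}s_i^*p_{s_i}^+\gamma_{ij}t_j^*+\sum_{i,j}p_{s_i}^-s_i^*\gamma_{ij}p_{t_j}^-t_j^* .$$
The first sum is the product of a contractive row, $\gamma(S)$ and a contractive column. For the second,
$$\|p_{s_i}^+\gamma_{ij}\|^2\le\|(\mathrm{id}\otimes T)(\gamma_{ij}\gamma_{ij}^*)\|\le\|\chi\|_2^2 .$$
The third is estimated in the same way. Hence $\|y_0\|_{\rm red}\le1+\eta/2$.

Put $a=Qa_0$, $c=Qc_0$ and $y=Qy_0$. By Lemma 3.1, these differ from $a_0,c_0,y_0$ by $O(\kappa)$ in reduced norm, uniformly in $X$. For large $d$, conditions 1, 2 and 4 therefore hold with $y$ in place of $Y$, and $\|y\|_{\rm red}<1+\eta$.

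It remains to control the norm in $\mathcal A$. Averaging over the torus gives an $\alpha$-invariant approximate unit $(e_\iota)$ of $\ker q$. Since $\|y(1-e_\iota)\|_{\mathcal A}\to\|y\|_{\rm red}$, we may take $Y=y(1-e_\iota)$ for large $\iota$. This changes neither $qy$ nor the allowed characters. ∎

## 4. Completely bounded approximation

We write $w_n=\mathrm{id}_{M_n}\otimes w$. Operators on $H$ act diagonally on $H^n$.

**Proposition 4.1.** *Let $M$ be a von Neumann algebra with separable predual which is finite-dimensional, properly infinite, or of type II₁. Given $n$ and $\eta>0$, there are means $\nu_g$ on its coisometries and $\nu_h$ on its isometries with the following property. For normal contractive linear maps $u_1,u_2,u_3:M\to B(H)$, put*
$$w(x)=\nu_g\nu_h\,u_1(g)u_2(g^*xh^*)u_3(h),$$
$$R=\nu_h\,u_3(h)^*u_3(h),\qquad R'=\nu_g\,u_1(g)u_1(g)^* .$$
*Then, for every contraction $X\in M_n(M)$ and all unit vectors $\xi,\zeta\in H^n$,*
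$$|\langle w_n(X)\xi,\zeta\rangle|\le\|R^{1/2}\xi\|\,\|R'^{1/2}\zeta\|+\eta.\tag{4.1}$$

**Proof.** *Finite-dimensional case.* Use Haar measure on $U(M)$. Invariance and linearity give
$$w(x)=\iint u_1(g)u_2(g^*h^*)u_3(hx)\,dg\,dh .$$
The map $\Psi(x)=\int u_3(h)^*u_3(hx)\,dh$ satisfies $\Psi(x'^*x)=\int u_3(hx')^*u_3(hx)\,dh$, so it is completely positive. By Cauchy–Schwarz, the left side of (4.1) is at most
$$\langle\Psi_n(X^*X)\xi,\xi\rangle^{1/2}\|R'^{1/2}\zeta\|\le\|R^{1/2}\xi\|\,\|R'^{1/2}\zeta\| .$$

*Properly infinite case.* Choose isometries $v_1,\dots,v_n$ with orthogonal ranges. Let $g^*$ and $h$ be uniformly distributed among them. For independent random permutations $\pi,\pi'$ and signs $\epsilon_i,\epsilon'_j$, the element
$$y=\sum_{i,j}\epsilon_i\epsilon'_j\,v_{\pi(i)}X_{ij}v_{\pi'(j)}^*$$
is a contraction, and
$$\langle w_n(X)\xi,\zeta\rangle=\mathbf E\Big\langle u_2(y)\sum_j\epsilon_j'u_3(v_{\pi'(j)})\xi_j,\ \sum_i\epsilon_iu_1(v_{\pi(i)}^*)^*\zeta_i\Big\rangle .$$
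Again Cauchy–Schwarz gives (4.1).

*Type II₁ case.* Choose $d$ as in Proposition 3.2, for a small parameter $\eta'$. Take for both means the mean $\nu$ of Section 2. Define
$$F(a,y,c)=\nu_g\nu_h\,u_1(ag)u_2(g^*yh^*)u_3(hc),$$
$$G(x,y)=\nu_h\,u_3(hx^*)^*u_3(hy),\qquad G'(x,y)=\nu_g\,u_1(xg)u_1(y^*g)^* .$$
By Lemma 2.3, $G$ is right harmonic and $G'$ is left harmonic. For finite families $a_i,c_j\in M$, Cauchy–Schwarz gives
$$\Big|\sum_{i,j}\langle F(a_i,y,c_j)\xi_j,\zeta_i\rangle\Big|^2\le\|y\|^2\sum_{j,j'}\langle G(c_{j'}^*,c_j)\xi_j,\xi_{j'}\rangle\sum_{i,i'}\langle G'(a_i,a_{i'}^*)\zeta_{i'},\zeta_i\rangle.\tag{4.2}$$

Apply Lemma 2.3 first to the average in $h$ and then to the average in $g$. This shows that $F$ is normal in $a$ and in $y$. It is normal in $c$ by (4.2) and (2.1). The invariance of the means now shows that $F$ is harmonic. Note that $w(x)=F(1,x,1)$.

By the Russo–Dye theorem, we may assume that $X$ is unitary. Take $a,Y,c$ from Proposition 3.2. Let $\mathbb E'$ denote $\mathbb E$ combined with averaging over the phases of all the letters. We claim that
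$$\mathbb E'F(a_i,Y,c_j)=w\big(E(a_iYc_j)\big).\tag{4.3}$$

It suffices to check this for one left word of $a_i$ and one right word of $c_j$. If they have no common letter, use Lemma 2.4 and $E\circ\alpha_\lambda=E$. If they share a letter, its total exponent in the two words is $2$, whereas its exponent in $Y$ is $0$ or $-1$. Both sides of (4.3) then vanish by phase averaging.

Lemma 2.4 also applies to the harmonic maps $(a,y,c)\mapsto G(ay,c)$ and $(a,y,c)\mapsto G'(a,yc)$, with one of the two words empty. It gives
$$\mathbb E'G(c_{j'}^*,c_j)=G\big(1,E(c_{j'}^*c_j)\big),\qquad \mathbb E'G'(a_i,a_{i'}^*)=G'\big(1,E(a_ia_{i'}^*)\big).$$
These are within $\eta'$ of $\delta_{jj'}R$ and $\delta_{ii'}R'$, respectively.

For every substitution of the letters, $Y$ has norm at most $1+\eta'$. Average (4.2) by Cauchy–Schwarz, and use (4.3) and $\|E(aYc)-X\|\le\eta'$. This gives (4.1) with an error that depends only on $n$ and $\eta'$, and tends to zero with $\eta'$. ∎

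**Proof of Theorem 2.** We may assume $\|u_i\|=1$. Bounded sets of maps into $B(H)$ are relatively compact for pointwise weak\* convergence, and matrix norm bounds pass to limits. We may therefore assume that $A$ is separable. Splitting $H$ into separable subspaces that reduce all four maps, we may also assume that $H$ is separable.

Extend the four maps normally to $A^{**}$. The hypothesis persists by separate weak\* continuity. The maps are supported on a central summand $M$ with separable predual. Write
$$M=M_1\oplus M_2\oplus M_3,$$
where $M_1$ is finite of type I, $M_2$ is properly infinite, and $M_3$ is of type II₁.

Fix $n$ and $\eta$. Let $\mathcal E$ be a trace-preserving expectation of $M_1$ onto a finite-dimensional unital subalgebra, extended by the identity on $M_2\oplus M_3$. Apply Proposition 4.1 to this subalgebra, to $M_2$ and to $M_3$. Call the resulting objects $w^{(k)},R_k,R'_k$, and put
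$$w=\big(w^{(1)}+w^{(2)}+w^{(3)}\big)\circ\mathcal E .$$

Combine the three pairs of averaging variables into $g=\sum\pm g_k$ and $h=\sum\pm h_k$, with independent random signs. Then $w(x)$ is an average of the operators
$$u_1(g)\,u_2\big(g^*\mathcal E(x)h^*\big)\,u_3(h),\qquad gg^*=h^*h=1 .$$
Hence $\|w-\varphi\circ\mathcal E\|\le\delta$.

Similarly, $\sum R_k$ is an average of $u_3(h)^*u_3(h)$, so $\sum R_k\le1$. Likewise $\sum R'_k\le1$. Summing (4.1) gives $\|w_n\|\le1+3\eta$.

Finally, let $n\to\infty$ and $\eta\to0$, and let the finite-dimensional subalgebras increase to a dense union in $M_1$. By normality, $\varphi\circ\mathcal E\to\varphi$ pointwise weak\*. Any cluster point of the maps $w$ has the required properties. ∎

## 5. Almost representations

We use three classical results.

- **Wittstock's decomposition** [15, Theorem 8.5]. If $w$ is a selfadjoint completely bounded map from a unital C\*-algebra into $B(H)$, there is a completely positive $\psi$ with $\|\psi\|\le\|w\|_{cb}$ such that $\psi\pm w$ are completely positive.
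- **Arveson's commutant lifting** [1, Theorem 1.3.1]. If $\psi=V^*\pi(\cdot)V$ is a minimal Stinespring dilation, there is a normal representation $\varrho$ of $\psi(A)'$, commuting with $\pi(A)$, such that $\varrho(x)V=Vx$.
- **Christensen's distance formula** [4]. For a representation $\pi$ and an operator $p$, one has $\operatorname{dist}(p,\pi(A)')=\frac12\|D\|_{cb}$, where $D(a)=[p,\pi(a)]$.

In the last situation, if $D\ne0$, the map
$$a\mapsto\begin{pmatrix}\pi(a)&D(a)/\|D\|\\0&\pi(a)\end{pmatrix}$$
is a homomorphism of norm at most $2$. Theorem 2 with $\delta=0$ therefore gives
$$\operatorname{dist}(p,\pi(A)')\le4\|D\|.\tag{5.1}$$
The existence of a universal constant in such an inequality is due to [13].

**Proof of Theorem 1.** Put $\varepsilon=\operatorname{def}(\varphi)$. All implied constants below are absolute.

The C\*-identity gives $\|\varphi\|^2\le\|\varphi\|+\varepsilon$, so $\|\varphi\|\le1+\varepsilon$. If $\varepsilon$ exceeds a fixed constant, take $\sigma=0$. We may thus suppose that $\varepsilon$ is small.

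*Reduction to unital maps.* Passing to the normal extension on $A^{**}$, we may assume that $A$ is unital. The selfadjoint element $\varphi(1)$ is within $2\varepsilon$ of a projection $e\in N$, and $\|\varphi-e\varphi(\cdot)e\|=O(\varepsilon)$. Replace $N$ by $eNe$, acting on $H$, and replace $\varphi$ by
$$a\mapsto e\varphi(a)e+\omega(a)\big(e-e\varphi(1)e\big),$$
where $\omega$ is a state. Now $\varphi$ is unital and selfadjoint, with defect $O(\varepsilon)$ and norm $1+O(\varepsilon)$.

*A completely positive approximation.* Apply Theorem 2 with $u_1=u_2=u_3=\varphi$. It gives $w$ with
$$\|w-\varphi\|=O(\varepsilon),\qquad \|w\|_{cb}\le1+O(\varepsilon).$$
We may replace $w$ by its selfadjoint part. Let $\psi$ be given by Wittstock's decomposition. Since $\psi-w$ is completely positive and $0\le\psi(1)-w(1)\le O(\varepsilon)$, we have $\|\psi-w\|=O(\varepsilon)$.

Compose $\psi$ with a conditional expectation onto $N$, and conjugate the result by the inverse square root of its value at $1$. We obtain a unital completely positive map $\psi:A\to N$ with $\|\psi-\varphi\|=O(\varepsilon)$. In particular, $\operatorname{def}(\psi)=O(\varepsilon)$.

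*A nearby representation.* Write $\psi=V^*\pi(\cdot)V$ minimally, and put $p=VV^*$. For $\|a\|\le1$,
$$\|(1-p)\pi(a)p\|^2=\|\psi(a^*a)-\psi(a)^*\psi(a)\|=O(\varepsilon).$$
By (5.1), $p$ is within $O(\sqrt\varepsilon)$ of a selfadjoint element of $\pi(A)'$.

The von Neumann algebra $\widetilde N=\varrho(N')'$ is injective and contains $p$ and $\pi(A)$. Apply a conditional expectation onto $\widetilde N$, and then take a spectral projection. This gives a projection $p'\in\widetilde N\cap\pi(A)'$ with $\|p'-p\|=O(\sqrt\varepsilon)$.

Hence $\|(1-p')V\|^2=O(\varepsilon)$, and
$$V'=p'V(V^*p'V)^{-1/2}$$
is an isometry with range projection $p'$. So $\sigma=V'^*\pi(\cdot)V'$ is a $*$-homomorphism. Its values commute with $N'$, and therefore lie in $N$.

Finally, $V^*p'V=1+O(\varepsilon)$ and
$$\psi(a)-V^*p'\pi(a)p'V=V^*(1-p')\pi(a)(1-p')V=O(\varepsilon)\|a\| .$$
Thus $\|\sigma-\varphi\|=O(\varepsilon)$. ∎

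For unital maps that are almost contractive, selfadjointness need not be assumed.

**Corollary 5.1.** *Let $N$ be injective, and let $\varphi:A\to N$ be unital and linear, with $\|\varphi\|\le1+\varepsilon$ and $\operatorname{def}(\varphi)\le\varepsilon$. Then $\varphi$ is within $C'\varepsilon$ of a $*$-homomorphism into $N$, where $C'$ is absolute.*

**Proof.** We may assume that $\varepsilon$ is small. For unitary $u$, both $\varphi(u)$ and $\varphi(u^*)$ have norm at most $1+\varepsilon$, and their two products are within $\varepsilon$ of $1$. Thus $\varphi(u)$ is within $O(\varepsilon)$ of a unitary, and $\|\varphi(u)^*-\varphi(u^*)\|=O(\varepsilon)$. By the Russo–Dye theorem, $\varphi$ is within $O(\varepsilon)$ of its selfadjoint part. Apply Theorem 1 to that part. ∎

**Remark 5.2.** The linear rate is optimal, since a map within $\delta$ of a $*$-homomorphism has defect at most $3\delta+\delta^2$. Johnson's notion of stability [10] also allows non-selfadjoint maps of arbitrary norm. For these, Theorem 2 provides a nearby completely bounded map, but we have not proved that there is a nearby homomorphism. Nor do we treat nonlinear maps.
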